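\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb, amsfonts}

\swapnumbers

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Kh}{\widetilde{\mathrm{Kh}}}
\newcommand{\HFK}{\widehat{\mathrm{HFK}}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\title{Gaps Between the Diagonals of Khovanov Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\noindent The reduced homology of M. Khovanov, \cite{Kh1}, \cite{Kh2}, can be sorted into diagonals, and the alternating sum of their dimensions is, up to sign, the determinant of the link. E. S. Lee showed that a non-split alternating link is {\em thin}, meaning that only one diagonal is occupied, \cite{Lee}. C. Manolescu \& P. Ozsv\'ath extended this to quasi-alternating links, \cite{MO}. The homology of a thin link has dimension equal to the determinant, the smallest value possible. A. Kotelskiy, L. Watson \& C. Zibrowius, \cite{KWZ3}, call any link with this last property an {\em A-link}, in analogy with L-spaces. The homology of an A-link lies on diagonals of one parity, so an A-link is thin provided that its occupied diagonals are consecutive. This leaves two questions. Is every A-link thin? More generally, can there be a gap between the occupied diagonals of a link?\\
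\ \\
\noindent We settle the first question, with coefficients in $\Z/2\Z$ as in \cite{KWZ3}: every A-link is thin. In fact, every link which is not thin occupies two adjacent diagonals. The corresponding statement for knot Floer homology is false. We do not settle the second question for all links. We prove that the absence of gaps is preserved, in a suitable sense, by gluing along Conway spheres, and we deduce that no arborescent link has a gap. Section \ref{sec:const} describes the main construction and states the results. The proofs occupy the remaining sections.\\
\ \\
\noindent{\bf Earlier work:} The first result comes from perturbing the Khovanov differential, in a way which respects the diagonals, until the homology is given by classical invariants. The idea of comparing Khovanov homology with an abelian theory of this kind is due to A. Daemi, \cite{Dae}. He used abelian gauge theory to construct a spectral sequence from odd Khovanov homology to the plane Floer homology of the branched double cover. Theorems \ref{thm:ss} and \ref{thm:poly} should be regarded as algebro-geometric counterparts of his spectral sequence, although their proofs do not use it. The gluing theorem rests on the immersed curve invariants of \cite{KWZ1}, \cite{KWZ2}, \cite{KWZ3}, and is modeled on the gluing theorems for thin links and A-links in \cite{KWZ3}.

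\section{The construction}\label{sec:const}

\subsection{Preliminaries}

\noindent Let $\F = \Z/2\Z$, and let $L$ be an oriented link in $S^{3}$ with a marked point. Its reduced Khovanov homology over $\F$ will be denoted $\Kh(L)$. This has a homological grading $i$ and a quantum grading $j$, with the unknot in bigrading $(0,0)$, and it does not depend on the marked point. We put
$$
\delta = i - j/2, \qquad P_{L}(t) = \sum_{\delta} \dim \Kh{}^{\delta}(L)\, t^{\delta}.
$$
The Khovanov differential raises $\delta$ by one. The values of $\delta$ for a given link lie in one coset of $\Z$, and we call the elements of this coset {\em diagonals}.

\begin{defn}
A diagonal $\delta$ is {\em occupied} if $\Kh{}^{\delta}(L) \neq 0$. The link $L$ is
\begin{enumerate}
\item {\em thin} if exactly one diagonal is occupied,
\item an {\em A-link} if $\dim \Kh(L) = \det(L)$,
\item {\em gapless} if every diagonal between two occupied diagonals is occupied.
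\end{enumerate}
\end{defn}

\noindent The signature $\sigma(L)$ is normalized to be $-2$ for the right handed trefoil. The branched double cover of $L$ is $\Sigma(L)$.

\subsection{Resolutions and the Tait graph}

\noindent Fix a connected diagram $D \subset S^{2}$ for $L$, with $n_{+}$ positive and $n_{-}$ negative crossings, and color its faces black and white in checkerboard fashion. Let $v_{0}$ and $w_{0}$ be the black and white faces adjacent to the marked point. The Tait graph $G$ has the black faces as vertices and the crossings as edges. Let $g+1$ be the number of its vertices.\\
\ \\
\noindent Put $\epsilon(c) = +1$ if the $0$-resolution of the crossing $c$ joins the two black quadrants, and $\epsilon(c) = -1$ otherwise. Let $e_{+}$ be the number of crossings with $\epsilon(c) = +1$. For a set $S$ of crossings, $D_{S}$ is the diagram obtained by taking the $1$-resolution at the crossings in $S$ and the $0$-resolution elsewhere.

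\begin{defn}
$F(S)$ is the spanning subgraph of $G$ whose edges are the crossings at which $D_{S}$ joins the black quadrants. We write $F_{\pm}(S)$ for the set of its edges with $\epsilon = \pm 1$, $a(S)+1$ for the number of its components, and $b(S)$ for its first Betti number.
\end{defn}

\noindent Since $D_{S}$ is the boundary of a regular neighborhood of $F(S)$, it has $a(S)+b(S)+1$ circles.

\subsection{A line bundle associated to the diagram}

\noindent Let $E$ be an elliptic curve over $\F$ with origin $o$, for instance $y^{2} + y = x^{3}$. Let $X \cong E^{g}$ be the abelian variety of tuples $(x_{v})$, indexed by the vertices of $G$, with $x_{v_{0}} = o$. Orient the edges of $G$ arbitrarily. An edge $c$ from $u$ to $v$ gives a homomorphism
$$
\phi_{c} : X \lra E, \qquad \phi_{c}(x) = x_{v} - x_{u}.
$$

\begin{defn}
The line bundle of the diagram is $\cL = \bigotimes_{c} \phi_{c}^{\ast}\,\cO_{E}(\epsilon(c)\, o)$.
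\end{defn}

\subsection{A cube of complexes}

\noindent The skyscraper sheaf $\cO_{o}$ has two convenient resolutions:
$$
K^{-} = \big[\cO_{E}(-o) \to \cO_{E}\big] \ \text{in degrees } -1, 0, \qquad
K^{+} = \big[\cO_{E} \to \cO_{E}(o)\big] \ \text{in degrees } 0, 1.
$$
In the derived category $K^{-} \cong \cO_{o}$ and $K^{+} \cong \cO_{o}[-1]$. To each crossing $c$ we assign a chain map $s_{c} : \cK_{c}^{0} \to \cK_{c}^{1}$ of complexes of vector bundles on $X$. It is the pullback under $\phi_{c}$ of
$$
\text{the inclusion } \cO_{E} \to K^{-} \text{ if } \epsilon(c) = -1, \qquad
\text{the projection } K^{+} \to \cO_{E} \text{ if } \epsilon(c) = +1.
$$
Let $\cK_{c}$ be the total complex of $s_{c}$, in which the degrees of $\cK_{c}^{1}$ are raised by one. The inclusion has cokernel $\cO_{E}(-o)[1]$ and the projection has kernel $\cO_{E}(o)[-1]$. Therefore
\begin{equation}\label{eqn:total}
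\cK := \bigotimes_{c} \cK_{c} \ \simeq\ \cL[-e_{+}].
\end{equation}
On the other hand, $\cK$ is the total complex of a cube whose vertices are
$$
\cK_{S} = \bigotimes_{c \notin S} \cK_{c}^{0} \otimes \bigotimes_{c \in S} \cK_{c}^{1}.
$$
Let $H_{S} = H^{\ast}(X, \cK_{S})$ denote hypercohomology. Filtering by $|S|$ gives a spectral sequence with $E_{1} = \bigoplus_{S} H_{S}$, converging to $H^{\ast}(X, \cK)$, in which $d_{1}$ is induced by the maps $s_{c}$. To a class of degree $m$ in $H_{S}$ we assign the grading
\begin{equation}\label{eqn:delta}
\delta = m + |S| - \tfrac{1}{2}(e_{+} + g + n_{+}).
\end{equation}
This is a shift of the total degree, so every differential $d_{r}$ raises it by one.\\
\ \\
\noindent{\bf Example:} Draw the positive Hopf link as a closed 2-braid, and color the innermost and outermost faces black. Then $X = E$, both crossings have $\epsilon = -1$, and $\cL = \cO_{E}(-2o)$. The four vertices of the cube carry the cohomology of $\cO_{E}$, $\cO_{o}$, $\cO_{o}$ and $\cO_{o} \otimes^{\mathbf{L}} \cO_{o}$. These have dimensions $2, 1, 1, 2$, as in the reduced Khovanov complex. The limit is $H^{1}(E, \cL)$, which has dimension $2$ and lies in $\delta = -\frac{1}{2}$.

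\subsection{Relationship with Khovanov homology}

\noindent In section \ref{sec:first} we prove

\begin{theorem}\label{thm:ss}
With the grading (\ref{eqn:delta}), $(E_{1}, d_{1})$ is isomorphic to the $\delta$-graded reduced Khovanov complex of $D$ over $\F$.
\end{theorem}

\noindent The cohomology of a line bundle on an abelian variety is given by Mumford's index theorem. In section \ref{sec:limit} we use it to obtain

\begin{theorem}\label{thm:poly}
Let $\nu$ be the rank of $H_{1}(\Sigma(L);\Z)$, and let $N$ be the order of its torsion subgroup. Then
$$
P_{L}(t) = N\, t^{\sigma(L)/2}\big(t^{1/2} + t^{-1/2}\big)^{\nu} + (1+t)\,R(t),
$$
where $R \in \Z[t^{\pm 1/2}]$ has non-negative coefficients.
\end{theorem}

\noindent This answers the first question of the introduction.

\begin{cor}\label{cor:alink}
Let $L$ be any link.
\begin{enumerate}
\item $L$ is an A-link if and only if it is thin.
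\item If $L$ is not thin, then it occupies two adjacent diagonals.
\item If the occupied diagonals lie among three consecutive ones, then $L$ is gapless.
\end{enumerate}
\end{cor}

\noindent{\bf Proof:} Each monomial of $R$ contributes to two adjacent diagonals. The first term of Theorem \ref{thm:poly} occupies $\nu+1$ consecutive diagonals. So unless $\nu = 0$ and $R = 0$, in which case $L$ is thin, two adjacent diagonals are occupied. This proves (2), and (3) follows. Since $\det(L) = |P_{L}(-1)|$, a link is an A-link exactly when its occupied diagonals differ by even integers. Thus (2) implies (1). $\Diamond$

\subsection{Gaps and Conway spheres}

\noindent A {\em tangle} will always have four endpoints, and may have closed components. A {\em rational closure} of a tangle is a link obtained by gluing a rational tangle to it.

\begin{defn}
A tangle is {\em gapless} if all of its rational closures are gapless.
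\end{defn}

\noindent The following two results are proved in section \ref{sec:glue}.

\begin{theorem}\label{thm:glue}
The union of two gapless tangles is a gapless link.
\end{theorem}

\noindent The {\em algebraic} tangles are those generated from rational tangles by rotation and tangle sum. Their closures are the {\em arborescent} links.

\begin{theorem}\label{thm:arb}
A sum of gapless tangles is gapless. Consequently, every algebraic tangle and every arborescent link is gapless. So is every link obtained from a connected alternating diagram by replacing at most two crossings with gapless tangles.
\end{theorem}

\subsection{Other theories}

\noindent Theorem \ref{thm:poly} depends on the coefficients. Over $\Q$, the reduced homology of the torus knot $T_{4,5}$ has Poincar\'e polynomial $4t^{-6} + 2t^{-5} + 3t^{-4}$, see \cite{DGR}, while $\sigma = -8$ and $\det = 5$. We do not know whether Corollary \ref{cor:alink} holds over $\Q$. It does not hold for knot Floer homology, where the diagonals are the values of the difference of the Maslov and Alexander gradings. In section \ref{sec:hfk} we record the following examples, which may be known to experts.

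\begin{prop}\label{prop:hfk}
Let $n \geq 2$, let $q > 2n(n-1)$ be odd, and let $K$ be the $(2,q)$-cable of $T_{n,n+1}$. Then $\dim \HFK(K) = \det(K)$, but $\HFK(K)$ has a gap of $2n-3$ consecutive diagonals.
\end{prop}

\section{The first page}\label{sec:first}

\noindent We identify the two complexes in Theorem \ref{thm:ss} by making both into modules over the same exterior algebra. This determines each edge map up to a scalar. Since we work over $\F$, it then suffices to show that the edge maps are non-zero.

\subsection{The Khovanov complex in terms of faces}

\noindent Take a variable $z_{f}$ for each face $f$ of $D$, and let
$$
\Lambda = \F[z_{f}]\big/\big(z_{f}^{2},\, z_{v_{0}},\, z_{w_{0}}\big).
$$
Let $V_{S}$ be the quotient of $\Lambda$ by the relations $z_{f} = z_{f'}$, one for each crossing, where $f$ and $f'$ are the faces which $D_{S}$ joins at that crossing. Thus $V_{S}$ is the exterior algebra on the regions of $S^{2} \setminus D_{S}$, with the two regions adjacent to the marked circle set to zero.\\
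\ \\
\noindent For a circle $C$ of $D_{S}$, let $X_{C}$ be the sum of the two adjacent regions. The regions and circles are the vertices and edges of a tree. Hence the $X_{C}$, for $C$ unmarked, form a basis for the linear part of $V_{S}$, while $X_{C} = 0$ for the marked circle. So $V_{S}$ is the group assigned to $D_{S}$ in the reduced Khovanov complex. A dot on an arc of $D$ separating the faces $f$ and $f'$ acts as $z_{f} + z_{f'}$. These sums generate $\Lambda$, and Khovanov's edge maps commute with dots. The edge maps are therefore $\Lambda$-linear. A merge sends $1$ to $1$, and a division into $C_{1}$ and $C_{2}$ sends $1$ to $X_{C_{1}} + X_{C_{2}}$.

\begin{lemma}\label{lem:unique}
Khovanov's edge map $V_{S} \to V_{S \cup \{c\}}$ is the only non-zero homogeneous $\Lambda$-linear map of its degree.
\end{lemma}

\noindent{\bf Proof:} Such a map is determined by the image of $1$. For a merge this image is a non-zero scalar, hence $1$. For a division it is a non-zero linear element annihilated by $X_{C_{1}} + X_{C_{2}}$, because the two corresponding dots agree on $V_{S}$. In an exterior algebra, the only linear elements annihilated by a non-zero linear element are its multiples. $\Diamond$\\
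\ \\
\noindent We now compute the grading, dropping $S$ from the notation $F(S)$, $a(S)$, $b(S)$. We write $|F|$ for the number of edges of $F$. We have
$$
|S| = e_{+} - |F_{+}| + |F_{-}|, \qquad a - b = g - |F|.
$$
The element $1 \in V_{S}$ has $i = |S| - n_{-}$ and $j = |S| + a + b + n_{+} - 2n_{-}$. Hence
\begin{equation}\label{eqn:one}
\delta(1) = \tfrac{1}{2}\big(|S| - a - b - n_{+}\big) = |F_{-}| - b + \tfrac{1}{2}(e_{+} - g - n_{+}),
\end{equation}
and each $z_{f}$ raises $\delta$ by one.

\subsection{Operators on the first page}

\noindent Let $\eta \in H^{1}(E, \cO_{E})$ and $\tau \in \Ext^{1}(\cO_{o}, \cO_{o})$ be the non-zero elements. We define morphisms $\cK_{S} \to \cK_{S}[1]$ in the derived category of $X$:
\begin{enumerate}
\item For a vertex $v$, $\eta_{v}$ is multiplication by the pullback of $\eta$ under $x \mapsto x_{v}$. In particular $\eta_{v_{0}} = 0$.
\item For an edge $c$ of $F(S)$, the factor of $\cK_{S}$ at $c$ is a shift of $\mathbf{L}\phi_{c}^{\ast}\cO_{o}$, and $\tau_{c}$ is $\phi_{c}^{\ast}\tau$ on this factor. For the other crossings $\tau_{c} = 0$.
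\end{enumerate}
These operators commute, as we are in characteristic 2, and they square to zero, as $\Ext^{2}$ vanishes on $E$. Each of them commutes with each $s_{c}$. This is clear except for $\tau_{c}$ and $s_{c}$ at the same crossing. There, one composition is zero by definition, and the other is pulled back from $\Ext^{1}(\cO_{E}, \cO_{o}) = 0$ or from $\Ext^{2}(\cO_{o}, \cO_{E}) = 0$. Thus $(E_{1}, d_{1})$ is a complex of modules over the exterior algebra on the $\eta_{v}$, $v \neq v_{0}$, and the $\tau_{c}$.

\begin{lemma}\label{lem:vertex}
The module $H_{S}$ is generated by one class, of degree $|F_{+}| - b$. Its annihilator is generated by the following elements:
\begin{enumerate}
\item $\tau_{c}$, for each crossing $c$ not in $F$;
\item $\eta_{u} + \eta_{v}$, for each edge of $F$ with ends $u$ and $v$;
\item $\sum_{c \ni v} \tau_{c}$, for each vertex $v$, where a loop is counted twice.
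\end{enumerate}
\end{lemma}

\noindent{\bf Proof:} Let $\phi_{F} : X \to E^{F}$ have components $\phi_{c}$, $c \in F$. Then
$$
\cK_{S} \cong \mathbf{L}\phi_{F}^{\ast}\,\cO_{0}\,[-|F_{+}|],
$$
where $\cO_{0}$ is the skyscraper sheaf at the origin of $E^{F}$. The $\tau_{c}$, $c \in F$, are pulled back from the standard basis of $\Ext^{1}(\cO_{0}, \cO_{0}) = T_{0}E^{F}$.\\
\ \\
\noindent The homomorphism $\phi_{F}$ is given by the coboundary map $\Z^{g} \to \Z^{F}$ of the graph $F$. Its kernel has rank $a$, and its cokernel is $H^{1}(F;\Z)$, which is free of rank $b$. After changing coordinates on $X$ and $E^{F}$ by invertible integer matrices, $\phi_{F}$ becomes
$$
E^{a} \times E^{r} \lra E^{r} \times E^{b}, \qquad (x,y) \mapsto (y,0).
$$
By the K\"unneth formula, $H^{\ast}(X, \mathbf{L}\phi_{F}^{\ast}\cO_{0})$ is the tensor product of
\begin{itemize}
\item $a$ copies of $H^{\ast}(E, \cO_{E}) = \F[\eta]/(\eta^{2})$;
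\item $r$ copies of $H^{\ast}(E, \cO_{o}) = \F$, on which $\eta$ and $\tau$ act as zero;
\item $b$ copies of the derived fiber of $\cO_{o}$ at $o$, which is $\F$ in each of the degrees $-1$ and $0$.
\end{itemize}
On a factor of the last kind, $\tau$ is the connecting map $\mathrm{Tor}_{1} \to \mathrm{Tor}_{0}$ for the extension $0 \to \cO_{o} \to \cO_{2o} \to \cO_{o} \to 0$. It is non-zero, since the fiber of $\cO_{2o}$ has dimension one.\\
\ \\
\noindent It follows that $\phi_{F}^{\ast}H^{1}(E^{F}, \cO)$ and $d\phi_{F}(T_{0}X)$ act as zero, and that $H_{S}$ is free of rank one over the exterior algebra on
$$
H^{1}(X, \cO)\big/\phi_{F}^{\ast}H^{1}(E^{F}, \cO) \ \oplus\ T_{0}E^{F}\big/d\phi_{F}(T_{0}X),
$$
with generator in degree $|F_{+}| - b$. The first of these two subspaces is spanned by the elements (2). Modulo the elements (1), the second is spanned by the elements (3). $\Diamond$

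\begin{lemma}\label{lem:nonzero}
For $c \notin S$, the map $H_{S} \to H_{S \cup \{c\}}$ induced by $s_{c}$ is non-zero.
\end{lemma}

\noindent{\bf Proof:} Of the two sets $S$ and $S \cup \{c\}$, let $S'$ be the one for which $c$ is not an edge of $F(S')$, and let $F$, $a$, $b$ refer to $S'$. Up to a shift, the cone of $s_{c} : \cK_{S} \to \cK_{S \cup \{c\}}$ is $\cK_{S'} \otimes \phi_{c}^{\ast}\cO_{E}(\pm o)$. In the coordinates of the previous proof, we see that $\cK_{S'}$ is a direct sum of $2^{b}$ shifted copies of $\cO_{Z}$, where $Z = \ker \phi_{F} \cong E^{a}$.\\
\ \\
\noindent If the ends of $c$ lie in one component of $F$, then $\phi_{c}$ vanishes on $Z$, and the cohomology of the cone has dimension $2^{a+b}$. Otherwise $\phi_{c}|_{Z}$ is a projection $E^{a} \to E$ in suitable coordinates. Since $H^{\ast}(E, \cO_{E}(\pm o))$ has dimension one, the cohomology of the cone then has dimension $2^{a+b-1}$. In both cases the dimension is at most $\dim H_{S'} = 2^{a+b}$. If the map were zero, it would be $\dim H_{S} + \dim H_{S \cup \{c\}}$, which is larger. $\Diamond$\\
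\ \\
\noindent{\bf Proof of Theorem \ref{thm:ss}:} Send $\eta_{v}$ to $z_{v}$, and send $\tau_{c}$ to $z_{w} + z_{w'}$, where $w$ and $w'$ are the white faces at $c$. The planar dual of $G$ is connected, and its cycle space over $\F$ is spanned by the stars of the vertices of $G$. So this identifies $\Lambda$ with the quotient of our exterior algebra by the elements (3) of Lemma \ref{lem:vertex}. These elements do not depend on $S$, and hence $(E_{1}, d_{1})$ is a complex of $\Lambda$-modules.\\
\ \\
\noindent The elements (1) and (2) become the defining relations of $V_{S}$, so $H_{S} \cong V_{S}$. By (\ref{eqn:delta}), the generator of $H_{S}$ has
$$
\delta = |F_{+}| - b + |S| - \tfrac{1}{2}(e_{+} + g + n_{+}) = |F_{-}| - b + \tfrac{1}{2}(e_{+} - g - n_{+}),
$$
in agreement with (\ref{eqn:one}). Each component of $d_{1}$ along an edge of the cube is $\Lambda$-linear, raises $\delta$ by one, and is non-zero by Lemma \ref{lem:nonzero}. By Lemma \ref{lem:unique} it is Khovanov's edge map. $\Diamond$

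\section{The limit}\label{sec:limit}

\noindent Let $Q$ be the symmetric integer $g \times g$ matrix of the quadratic form
$$
\sum_{c} \epsilon(c)\,(x_{v} - x_{u})^{2}, \qquad x_{v_{0}} = 0,
$$
where $u$ and $v$ are the ends of $c$. Then $-Q$ is the Goeritz matrix of the white checkerboard surface, and it presents $H_{1}(\Sigma(L);\Z)$. The formula of Gordon and Litherland, \cite{GL}, states that $\sigma(L) = \mathrm{sign}(-Q) - \mu$, where $\mu$ is the sum of $-\epsilon(c)$ over the crossings whose oriented resolution joins the white quadrants. These are the positive crossings with $\epsilon = -1$ and the negative crossings with $\epsilon = +1$. So $\mu = n_{+} - e_{+}$, and
\begin{equation}\label{eqn:GL}
\sigma(L) = e_{+} - n_{+} - \mathrm{sign}(Q).
\end{equation}

\noindent We use the following facts about a line bundle $\mathcal{M}$ on an abelian variety $Y$, \cite[\S 16]{Mum}. They may be checked after extending scalars to $\overline{\F}$.
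\begin{enumerate}
\item $\chi(\mathcal{M})^{2}$ is the degree of the homomorphism from $Y$ to its dual defined by $\mathcal{M}$.
\item If $\chi(\mathcal{M}) \neq 0$, then $H^{m}(Y, \mathcal{M}) \neq 0$ for exactly one $m$. For any ample $\mathcal{A}$, this $m$ is the number of positive roots, with multiplicity, of the polynomial $n \mapsto \chi(\mathcal{M} \otimes \mathcal{A}^{n})$.
\end{enumerate}

\begin{lemma}\label{lem:limit}
Let $m_{0}$ be the number of negative eigenvalues of $Q$. Then
$$
\sum_{m} \dim H^{m}(X, \cL)\, t^{m} = N\, t^{m_{0}} (1+t)^{\nu}.
$$
\end{lemma}

\noindent{\bf Proof:} For a homomorphism $f : X \to E$, let $[f] = f^{\ast}\cO_{E}(o)$, and write $\mathrm{Pic}(X)$ additively. By the theorem of the cube, $B(f,f') = [f+f'] - [f] - [f']$ is additive in each variable. Since $\cO_{E}(o)$ is symmetric, $[nf] = n^{2}[f]$. Let $f_{1}, \ldots, f_{g}$ be any basis for the group generated by the coordinates $x_{v}$. For a symmetric integer matrix $M$, put
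$$
\cL_{M} = \sum_{k} M_{kk}[f_{k}] + \sum_{k<l} M_{kl}\,B(f_{k}, f_{l}).
$$
Then $[\sum n_{k}f_{k}] = \cL_{M}$ for $M_{kl} = n_{k}n_{l}$. Hence $\cL = \cL_{Q}$, with $Q$ written in this basis.\\
\ \\
\noindent Choose the basis so that $Q = Q' \oplus 0$, with $Q'$ non-singular and the zero block of size $\nu$. Then $|\det Q'| = N$, and $\cL$ is the exterior tensor product of $\cL_{Q'}$ on $E^{g-\nu}$ with the trivial bundle on $E^{\nu}$. The latter contributes the factor $(1+t)^{\nu}$.\\
\ \\
\noindent Identify $E^{g-\nu}$ with its dual by the principal polarization $\cL_{I}$. The homomorphism defined by $\cL_{M}$ is then the matrix $M$, which has degree $\det(M)^{2}$. By (1), the polynomial $\chi(\cL_{Q'+nI})$ is $\pm\det(Q' + nI)$. Its positive roots correspond to the negative eigenvalues of $Q'$. By (2), the cohomology of $\cL_{Q'}$ has dimension $N$ and lies in degree $m_{0}$. $\Diamond$\\
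\ \\
\noindent{\bf Proof of Theorem \ref{thm:poly}:} By (\ref{eqn:total}) and (\ref{eqn:delta}), $H^{m}(X, \cL)$ appears in $E_{\infty}$ in the grading $\delta = m + \frac{1}{2}(e_{+} - g - n_{+})$. We have $m_{0} = \frac{1}{2}(g - \nu - \mathrm{sign}(Q))$, so by (\ref{eqn:GL}) the degree $m_{0}$ corresponds to $\delta = \frac{1}{2}(\sigma(L) - \nu)$. By Lemma \ref{lem:limit}, the Poincar\'e polynomial of $E_{\infty}$ is
$$
N\, t^{\sigma(L)/2}\big(t^{1/2} + t^{-1/2}\big)^{\nu}.
$$
By Theorem \ref{thm:ss}, that of $E_{2}$ is $P_{L}(t)$. Each $d_{r}$ raises $\delta$ by one. Passing from one page to the next therefore subtracts $1+t$ times a polynomial with non-negative coefficients. $\Diamond$

\section{Gluing along Conway spheres}\label{sec:glue}

\subsection{Multicurves (following \cite{KWZ3})}

\noindent Kotelskiy, Watson and Zibrowius assign to a tangle $T$, with a marked endpoint, a finite collection $\Kh(T)$ of graded immersed curves in the four-punctured sphere. We need the following properties over $\F$. The first is the classification in \cite{KWZ2}, the second is the pairing theorem of \cite{KWZ1}, and the third is the computation of $\delta$-gradings in \cite{KWZ3}.
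\begin{enumerate}
\item Every component of $\Kh(T)$ has a slope in $\Q P^{1}$ and is of one of two types, {\em rational} or {\em special}. For a rational tangle there is a single component. It is rational, and has the slope of the tangle.
\item If $L = T_{1} \cup T_{2}$, then the direct sum of the Floer homologies $\HF(\gamma, \gamma')$, over the components $\gamma$ of the mirror of $\Kh(T_{1})$ and $\gamma'$ of $\Kh(T_{2})$, is $\Kh(L) \oplus \Kh(L)$ as a relatively $\delta$-graded vector space. The two copies lie in the same gradings.
\item If $\gamma$ and $\gamma'$ have different slopes, then $\HF(\gamma, \gamma')$ is non-zero and lies in a single grading $d(\gamma, \gamma')$. If they have the same slope and different types, it is zero. If they have the same slope and type, it occupies two adjacent gradings, $d(\gamma, \gamma') - 1$ and $d(\gamma, \gamma')$. With a suitable sign convention for the grading, $d(\gamma, \gamma') + d(\gamma', \gamma)$ is $0$ for equal slopes and $-1$ otherwise, and $d(\gamma, \gamma') + d(\gamma', \gamma'') = d(\gamma, \gamma'')$ when the three slopes are in cyclic order.
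\end{enumerate}
Neither the sign convention nor an overall shift affects the existence of gaps, so we take $d$ to be integer valued. Identify the circle of slopes with $\R/\Z$. The last two identities say that we can lift the slope of each curve to a real number $\varphi(\gamma)$, its {\em phase}, so that
$$
d(\gamma, \gamma') = \lfloor \varphi(\gamma') - \varphi(\gamma) \rfloor.
$$
Indeed, fix the phase of one curve $\gamma_{0}$ and use the formula with $\gamma = \gamma_{0}$ to define the others. Both sides satisfy the two identities, and these determine all the values from those with $\gamma = \gamma_{0}$.

\subsection{Configurations}

\noindent Only the phases and types will matter, so we isolate them.

\begin{defn}
A {\em configuration} is a finite set whose elements each have a phase $\varphi \in \R$ and a type, rational or special. A pair of elements $(\gamma, \gamma')$ {\em occupies} $k \in \Z$ if either
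\begin{enumerate}
\item $k < \varphi(\gamma') - \varphi(\gamma) < k+1$, or
\item $\varphi(\gamma') - \varphi(\gamma) \in \{k, k+1\}$, and $\gamma$, $\gamma'$ have the same type.
\end{enumerate}
For configurations $A$ and $B$, $O(A,B)$ is the set of integers occupied by pairs in $A \times B$. Let $r_{x}$ consist of one rational element of phase $x$. We call $A$ {\em gapless} if $O(r_{x}, A)$ is a non-empty interval of integers for every $x \in \R$.
\end{defn}

\noindent Since $O(B,A) = -1 - O(A,B)$, we could equally use $O(A, r_{x})$. Translating all the phases of a gapless configuration, or negating them all, gives a gapless configuration.\\
\ \\
\noindent By the properties above, the occupied diagonals of $T_{1} \cup T_{2}$ are given, up to sign and translation, by $O(A,B)$ for the configurations of the two multicurves. The configuration of a gapless tangle is gapless. When $x$ lifts a rational slope, the required condition comes from a rational closure, whose homology is non-zero. Any other $x$ is not congruent modulo $\Z$ to a phase, and can be moved to a lift of a rational slope without changing $O(r_{x}, A)$. Theorem \ref{thm:glue} is therefore a consequence of

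\begin{prop}\label{prop:config}
If $A$ and $B$ are gapless configurations, then $O(A,B)$ is an interval of integers.
\end{prop}

\noindent We say that a phase of a configuration is {\em rational}, or {\em special}, if all the elements with that phase are of that type.

\begin{lemma}\label{lem:tail}
Let $B$ be a gapless configuration.
\begin{enumerate}
\item Consecutive phases of $B$ differ by at most $1$.
\item The phases of $B$ are not all special and congruent to each other modulo $\Z$.
\item Suppose that $\beta$ and $\beta+1$ are consecutive phases and both are special. Then either every phase $\geq \beta$, or every phase $\leq \beta+1$, is special and lies in $\beta + \Z$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof:} If consecutive phases $\beta < \beta'$ differ by more than $1$, choose $x$ with $\beta < x < x+1 < \beta'$ and not congruent to any phase. Then $O(r_{x}, B)$ contains a negative and a positive integer, but not $0$. This proves (1). If (2) failed, $O(r_{\beta}, B)$ would be empty for any phase $\beta$.\\
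\ \\
\noindent In (3) we have $0 \notin O(r_{\beta}, B)$, so $O(r_{\beta}, B)$ has no positive elements or no negative elements. An element of $B$ contributes nothing to this set only if it is special with phase in $\beta + \Z$. This gives the two alternatives. $\Diamond$\\
\ \\
\noindent{\bf Proof of Proposition \ref{prop:config}:} Suppose not. After translating $B$ by an integer, $O(A,B)$ contains a negative and a positive integer, but not $0$. Thus, for all phases $\alpha$ of $A$ and $\beta$ of $B$:
\begin{itemize}
\item[(i)] $\beta - \alpha \notin (0,1)$;
\item[(ii)] if $\beta - \alpha \in \{0,1\}$, then one of these two phases is rational and the other is special.
\end{itemize}
The situation is preserved by the two operations
$$
(A,B) \mapsto (B-1,\, A), \qquad (A,B) \mapsto (-A,\, 1-B),
$$
applied to the phases. Each replaces $\beta - \alpha$ by $1 - (\beta - \alpha)$, and so negates $O(A,B)$.\\
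\ \\
\noindent{\bf Step I.} {\em We may assume that $A$ has a rational phase $\alpha$ for which $\alpha$ and $\alpha+1$ are consecutive special phases of $B$.}\\
\ \\
\noindent There is a pair of phases with $\beta - \alpha \leq 0$ and a pair with $\beta - \alpha \geq 1$. Pass from one to the other by repeatedly replacing one of the two phases by a consecutive one. By Lemma \ref{lem:tail}(1), each step changes $\beta - \alpha$ by at most $1$. By (i), some step changes it from $0$ to $1$. Using the first operation, we may assume that this step changes the phase in $B$. So $A$ has a phase $\alpha$ for which $\alpha$ and $\alpha+1$ are consecutive phases of $B$.\\
\ \\
\noindent By (ii), we are done unless $\alpha$ is special in $A$ while $\alpha$ and $\alpha+1$ are rational in $B$. In that case, parts (2) and (1) of Lemma \ref{lem:tail} give a phase $\alpha'$ of $A$, consecutive to $\alpha$, with $0 < |\alpha' - \alpha| \leq 1$. If $|\alpha' - \alpha| < 1$, then one of $\alpha - \alpha'$ and $\alpha + 1 - \alpha'$ violates (i). Hence $\alpha' = \alpha \pm 1$, and $\alpha'$ is special by (ii). Now $A$ has two consecutive special phases, differing by $1$, and the larger of them is a rational phase of $B$. The first operation puts this in the required form.\\
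\ \\
\noindent{\bf Step II.} {\em We may assume that the least phase $\alpha$ of $A$ has the following property:}
\begin{quotation}
$(\ast)$ \ $\alpha$ is a phase of both $A$ and $B$, and every phase of $B$ which is $\geq \alpha$ is special and lies in $\alpha + \Z$.
\end{quotation}
The second operation preserves the conclusion of Step I and exchanges the two alternatives in Lemma \ref{lem:tail}(3). So we may assume that some phase satisfies $(\ast)$. Let $\alpha$ be the least one which does.\\
\ \\
\noindent Suppose that $A$ has a smaller phase, and let $\alpha'$ be the one preceding $\alpha$. Then $0 < \alpha - \alpha' \leq 1$ and $\alpha$ is a special phase of $B$. By (i) and (ii), $\alpha' = \alpha - 1$ and $\alpha'$ is rational. By Lemma \ref{lem:tail}(2), $B$ also has a phase below $\alpha$. Let $\beta'$ be the one preceding $\alpha$. Then $0 \leq \beta' - \alpha' < 1$, so by (i) and (ii) we have $\beta' = \alpha - 1$ and $\beta'$ is special. Thus $\alpha - 1$ satisfies $(\ast)$, contrary to the choice of $\alpha$.\\
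\ \\
\noindent{\bf Step III.} Choose $(\gamma, \gamma') \in A \times B$ occupying a positive integer. Then
$$
\varphi(\gamma') \geq \varphi(\gamma) + 1 \geq \alpha + 1.
$$
By $(\ast)$, $\gamma'$ is special and its phase lies in $\alpha + \Z$. Since the pair occupies some integer, either $\varphi(\gamma) \notin \alpha + \Z$ or $\gamma$ is special. By $(\ast)$ and Lemma \ref{lem:tail}(1), each of $\alpha+1, \alpha+2, \ldots, \varphi(\gamma')$ is a special phase of $B$. One of these lies in the interval $(\varphi(\gamma), \varphi(\gamma)+1]$. An element of $B$ with that phase forms, with $\gamma$, a pair occupying $0$. This is a contradiction. $\Diamond$

\subsection{Substitution}

\noindent A {\em template} is a link diagram in the complement of finitely many disjoint discs in $S^{2}$, with four endpoints on the boundary of each disc.

\begin{cor}\label{cor:template}
If every link obtained by filling a template with rational tangles is gapless, then so is every link obtained by filling it with gapless tangles.
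\end{cor}

\noindent{\bf Proof:} Number the discs. We show by induction on $k$ that a link is gapless if the first $k$ discs contain gapless tangles and the others contain rational tangles. The case $k = 0$ is the hypothesis. For $k > 0$, the tangle outside the $k^{th}$ disc is gapless by the inductive hypothesis. Now apply Theorem \ref{thm:glue}. $\Diamond$\\
\ \\
\noindent We verify the hypothesis with two standard tools. First,
$$
P_{L \# L'} = P_{L}P_{L'}, \qquad P_{L \sqcup L'} = \big(t^{1/2} + t^{-1/2}\big)P_{L}P_{L'},
$$
so connected sums and split unions of gapless links are gapless. Second, for a connected diagram, $\Kh(L)$ is the homology of a complex with one generator for each spanning tree of $G$, \cite{CK}, \cite{Weh}. Up to an overall constant, the $\delta$-grading of this generator is the number of edges of the tree with $\epsilon = -1$.\\
\ \\
\noindent Every rational tangle, other than the two crossingless ones, has a connected alternating diagram. We always use such a diagram. The sign $\epsilon$ is constant on it, and it contributes to $G$ a subgraph attached at two vertices. A spanning tree of $G$ meets this subgraph in a spanning forest with one or two components. So the number of edges of the tree inside the tangle takes one of two consecutive values.\\
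\ \\
\noindent{\bf Proof of Theorem \ref{thm:arb}:} Two-bridge links are thin, apart from the two component unlink, which is gapless. Hence rational tangles are gapless.\\
\ \\
\noindent Consider the template with three discs whose fillings are the numerator closures of $T_{1} + T_{2} + T_{3}$, and let the $T_{k}$ be rational. If one of them is the vertical crossingless tangle, the link is built from two-bridge links and unknots by connected sums and split unions, and so is gapless. Horizontal crossingless tangles can be omitted from the sum, and if nothing remains the link is an unlink. In the remaining case, color the faces above and below the sum black. The subgraphs of the tangles are then connected in parallel, and a spanning tree joins the two terminal vertices inside exactly one of them. The number of its edges with $\epsilon = -1$ therefore takes one of two consecutive values, and the link is gapless.\\
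\ \\
\noindent By Corollary \ref{cor:template}, every filling of this template by gapless tangles is gapless. Letting $T_{3}$ run over the rational tangles shows that $T_{1} + T_{2}$ is gapless whenever $T_{1}$ and $T_{2}$ are. Rotating a tangle does not change its set of rational closures. Hence all algebraic tangles, and all arborescent links, are gapless.\\
\ \\
\noindent Finally, form a template by removing neighborhoods of at most two crossings from a connected alternating diagram, and fill it with rational tangles. The sign $\epsilon$ is constant outside the discs. In each connected piece of the resulting diagram, all spanning trees have the same number of edges, and the number inside each disc takes one of two consecutive values. So the occupied diagonals of each piece lie among three consecutive ones. Each piece is gapless by Corollary \ref{cor:alink}(3), and hence so is their split union. Corollary \ref{cor:template} completes the proof. $\Diamond$

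\section{Knot Floer homology}\label{sec:hfk}

\noindent{\bf Proof of Proposition \ref{prop:hfk}:} The knot $T_{n,n+1}$ is an L-space knot of genus $h = n(n-1)/2$. Since $q/2 \geq 2h-1$, its cable $K$ is an L-space knot, \cite{Hed}. The genus of $K$ is $h' = 2h + (q-1)/2$, and $h' < q$ because $q > 4h$.\\
\ \\
\noindent Let $0 = s_{0} < s_{1} < \cdots$ be the elements of the semigroup generated by $n$ and $n+1$. Then $\Delta_{T_{n,n+1}}(t) = (1-t)\sum_{k} t^{s_{k}}$, and so
$$
\Delta_{K}(t) = \Delta_{T_{n,n+1}}(t^{2})\,\frac{1+t^{q}}{1+t} = (1+t^{q})\sum_{k}\big(t^{2s_{k}} - t^{2s_{k}+1}\big).
$$
In degrees at most $h'$ the factor $1+t^{q}$ can be ignored. In those degrees the positive coefficients have even exponents and the negative ones have odd exponents. By the symmetry of $\Delta_{K}$, which has degree $2h'$, the same holds in all degrees. For an L-space knot, $\dim \HFK(K)$ is the sum of the absolute values of the coefficients, \cite{OS}. Here this sum is $|\Delta_{K}(-1)| = \det(K)$.\\
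\ \\
\noindent The gradings are also determined in \cite{OS}. List the generators by decreasing Alexander grading $A_{0} > A_{1} > \cdots$. Then $M_{0} = 0$, and $M_{l} - M_{l+1}$ equals $2(A_{l} - A_{l+1}) - 1$ for $l$ even and $1$ for $l$ odd. So in non-negative Alexander gradings the generators have
$$
(A, M) = (h' - 2s_{k},\, -2k) \quad \text{or} \quad (h' - 2s_{k} - 1,\, -2k-1).
$$
In both cases $M - A = -h' + 2(s_{k} - k)$. The symmetry of $\HFK$ negates $A$ and preserves $M - A$, so no other values occur. The sequence $s_{k} - k$ is non-decreasing and begins with $0$ and $n-1$. Both of these values occur, since $2n \leq h'$. Thus the diagonals $-h'$ and $-h' + 2n - 2$ are occupied, and the $2n-3$ diagonals between them are not. $\Diamond$

\end{document}
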